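\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}{Problem}
\newtheorem{mainthm}{Theorem}

\newcommand\A{\mathbb{A}}
\newcommand\B{\mathbb{B}}
\newcommand\p{\mathbb{P}}
\newcommand\q{\mathbb{Q}}
\newcommand\Acal{\mathcal{A}}
\newcommand\Ccal{\mathcal{C}}
\newcommand\Dcal{\mathcal{D}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\Ical{\mathcal{I}}
\newcommand\Mcal{\mathcal{M}}
\newcommand\Ocal{\mathcal{O}}
\newcommand\Pcal{\mathcal{P}}
\newcommand\Tcal{\mathcal{T}}
\newcommand\dom{\operatorname{dom}}
\newcommand\supp{\operatorname{supp}}
\newcommand\res{\upharpoonright}
\newcommand\MA{\textsf{MA}_{\omega_1}}

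\begin{document}

\title{A Five Element Basis with a Large Continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, relative to a measurable cardinal, that a five element basis for the uncountable linear orders is consistent with an arbitrarily large continuum. In particular, Shelah's conjecture that every Aronszajn line contains a Countryman line does not imply $2^\omega \le \omega_2$. Our only restriction on the continuum is that its cofinality be at least $\omega_2$, and this restriction is necessary. The main tool is an iteration theorem for proper forcings which are c.c.c.\ over a small complete subalgebra.
\end{abstract}

\maketitle

\section{Introduction}

An uncountable linear order either contains a copy of $\omega_1$, of its converse $\omega_1^*$, or of an uncountable set of reals, or else it is by definition an \emph{Aronszajn line}. Shelah \cite{shelah} constructed a \emph{Countryman line}, that is, an uncountable linear order $C$ such that $C^2$ is covered by countably many chains. Such a line is Aronszajn, and no uncountable order embeds into both $C$ and $C^*$. So a basis for the uncountable linear orders has at least five members.\footnote{A \emph{basis} for a class of linear orders is a subclass such that each order in the class contains a copy of some order in the subclass.} \emph{Shelah's conjecture} is the statement that every Aronszajn line contains a Countryman line. Moore \cite{five} derived it from the Proper Forcing Axiom. Together with work of Baumgartner \cite{baumgartner}, Abraham and Shelah \cite{AS}, and Todor\v{c}evi\'{c} \cite{lipschitz}, this showed that a five element basis is consistent.

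In the known models of a five element basis, $2^\omega = \omega_2$. Moore's proof uses the Bounded Proper Forcing Axiom and the Mapping Reflection Principle, each of which implies this equality \cite{mrp}. The later reductions of the large cardinal hypothesis, by K\"onig, Larson, Moore, and Veli\v{c}kovi\'{c} \cite{KLMV} and by Krueger and Moore \cite{KM}, rely on countable support iterations, which cannot produce a larger value. Whether classification theorems of this kind themselves determine the continuum is a central theme in the study of forcing axioms (see \cite{continuum}). In one direction, a finite basis for the uncountable linear orders refutes \textsf{CH}. Krueger and Martinez Mendoza \cite{KMM} recently investigated how much of the theory of Aronszajn lines is compatible with \textsf{CH}. Their article is the starting point for this one, in which we take up the other direction: does a five element basis, or Shelah's conjecture, imply that $2^\omega \le \omega_2$?

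For sets of reals alone the answer is negative. Abraham, Rubin, and Shelah \cite{ARS} showed that all $\omega_1$-dense sets of reals can be isomorphic while $2^\omega > \omega_2$, by a long c.c.c.\ iteration over a prepared ground model. This route is closed for Aronszajn lines. Moore \cite{mho} constructed a counterexample to Shelah's conjecture from a weak club guessing principle $\mho$, and $\mho$ holds after any c.c.c.\ forcing which adds a Cohen or a random real. Asper\'o and Mota \cite{AM} introduced iterations with side conditions which force the failure of $\mho$ with a large continuum. Further results of this type, including the consistency of Moore's principle Measuring with a large continuum, appear in work of Golshani and Shelah \cite{GS} and of Asper\'o and Golshani \cite{AG}. To our knowledge, Shelah's conjecture has not been obtained by these methods. We prove:

\begin{mainthm} \label{main}
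Suppose that $\lambda$ is measurable and $\kappa$ is an infinite cardinal with $\kappa^{<\lambda} = \kappa$. Then there is a proper $\lambda$-c.c.\ forcing which forces:
\begin{enumerate}
\item $\lambda = \omega_2$ and $2^\omega = \kappa$;
\item there is a set of reals $X$ of size $\omega_1$ such that for every Countryman line $C$, the orders $X$, $\omega_1$, $\omega_1^*$, $C$, and $C^*$ form a basis for the uncountable linear orders.
\end{enumerate}
\end{mainthm}

For example, $\kappa = \lambda^+$ gives a five element basis with $2^\omega = \omega_3$. Over a model of \textsf{GCH}, any $\kappa$ of cofinality at least $\lambda$ is allowed. This is optimal, since a finite basis implies that $\mathrm{cf}(2^\omega) \ge \omega_2$ (Proposition \ref{optimal}). The model also satisfies $\MA$, Chang's Conjecture, Measuring, and the statement that any two normal Aronszajn trees are club isomorphic.

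Our iteration has length only $\lambda$, and a single step deals with $\kappa$ many tasks at once. Each step adds one club subset of $\omega_1$ and then forces with a large c.c.c.\ poset built from this club. The property we preserve, called \emph{narrowness}, says that the forcing is proper and is c.c.c.\ over a complete subalgebra of size less than $\lambda$. The tasks of one step can interfere with each other, so we carry out a maximal independent family of them and show that progress can be made on each of the others. For colorings of Aronszajn trees, progress means that a certain closed set gets smaller. The iteration is designed to force Chang's Conjecture, which implies that this cannot happen $\omega_2$ many times.

Several ingredients are adapted from earlier work. Finite chains of models as side conditions are due to Todor\v{c}evi\'{c} \cite{pfa}, and their use in place of countable supports follows \cite{AM}. Short iterations with wide steps occur in the c.c.c.\ setting in \cite{BS}. Our club poset is a finite condition relative of the poset in \cite{mrp}. The use of a maximal filter of closed sets comes from the work of Fremlin \cite{fremlin} and Balogh \cite{balogh} on perfect preimages of $\omega_1$. The poset for club isomorphisms is from \cite{AS}, and our treatment of sets of reals builds on the club method of \cite{ARS}.

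The article is organized as follows. Section \ref{background} collects background. Sections \ref{narrow}--\ref{uncountable} prove the iteration theorem and make no reference to linear orders. Sections \ref{club}--\ref{reals} develop the posets used at successor steps. Sections \ref{model} and \ref{basis} prove Theorem \ref{main}, and Section \ref{problems} contains the optimality result and some questions.

\section{Background on Trees and Forcing} \label{background}

An \emph{$\omega_1$-tree} is a tree of height $\omega_1$ with countable levels, not necessarily rooted. It is \emph{normal} if it is rooted and Hausdorff, and above each element there are uncountably many elements, two of which are incomparable. Trees $S$ and $T$ are \emph{club isomorphic} if $S \res D \cong T \res D$ for some club $D \subseteq \omega_1$. Subtrees of ${}^{<\omega_1}2$ are always downwards closed. Such a tree is \emph{coherent} if any two elements of the same height differ in only finitely many places. For incomparable $s$ and $t$, $\Delta(s,t)$ is the height of their meet $s \wedge t$. Ordinals $\xi \le \eta$ lie in the same \emph{block} of a club $D$ if $D \cap (\xi,\eta] = \emptyset$.

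We use the following known facts.
\begin{enumerate}
\item[(F1)] For every Aronszajn line $L$ there is a normal Aronszajn tree $S \subseteq {}^{<\omega_1}2$ each of whose antichains, ordered lexicographically, embeds into $L$. (Prune a binary partition tree of $L$; see \cite[Sec.\ 5]{trees}.)
\item[(F2)] There is a normal coherent Aronszajn tree $T \subseteq {}^{<\omega_1}2$ (\cite{walks}).
\item[(F3)] In a tree with no uncountable chain, any uncountable family of pairwise disjoint finite sets has an infinite subfamily in which elements of different sets are incomparable (\cite{BMR} and the Dushnik--Miller theorem).
\item[(F4)] $\MA$ implies that Aronszajn trees are special, that every uncountable subset of a c.c.c.\ poset has an uncountable pairwise compatible subset, and that every Countryman line embeds into all of its uncountable suborders. (For the last statement see \cite[Th.\ 2.1.12]{walks} and the discussion in \cite[Sec.\ 4]{MT}.)
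\item[(F5)] If $r_\xi$, for $\xi$ in a club subset of $\omega_1$, are conditions in a c.c.c.\ poset, then some condition forces that $\{ \xi : r_\xi \in \dot G \}$ is stationary.
\end{enumerate}

\emph{Measuring} states that if $B_\delta$ is a closed subset of $\delta$ for each $\delta < \omega_1$, then there is a club $D$ such that for all $\delta \in D$ there is $\gamma < \delta$ for which $D \cap (\gamma,\delta)$ is either contained in $B_\delta$ or disjoint from it. By intersecting clubs, countably many closed subsets of each $\delta$ can be handled at once. We use \emph{Chang's Conjecture} in the following form: for some large regular $\theta$, every element of $H(\theta)$ belongs to some $Z \prec H(\theta)$ with $Z \cap \omega_1$ countable and $Z \cap \omega_2$ uncountable.

For the rest of the article, fix $\lambda$ and $\kappa$ as in Theorem \ref{main}. A set is \emph{small} if it has size less than $\lambda$. The forcings we build have size at most $\kappa$, and we regard them as members of $H(\kappa^+)$. Let $\chi = (2^\kappa)^+$ and let $\theta$ be a regular cardinal with $H(\chi) \in H(\theta)$. A \emph{model} is a countable elementary submodel of $H(\theta)$ containing $\kappa$ and $\lambda$. We write $\delta_M$ for $M \cap \omega_1$.

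\section{Narrow Forcings} \label{narrow}

An \emph{algebra} is a complete Boolean algebra, and subalgebras are complete subalgebras. For an algebra $\B$ and any set $N$, define
$$
g(N,\B) = \bigwedge \Big\{ \bigvee (\Dcal \cap N) : \Dcal \in N \text{ is a maximal antichain of } \B \Big\}.
$$
If $N$ is a model containing $\B$, then a condition is $N$-generic iff it is below $g(N,\B)$, and for every $\Dcal \subseteq \B$ in $N$,
\begin{equation} \label{sup}
g(N,\B) \wedge \bigvee \Dcal = g(N,\B) \wedge \bigvee (\Dcal \cap N).
\end{equation}

\begin{defn}
An algebra $\B$ is \emph{narrow} if there is a small set $Y \subseteq \B$ such that for club many models $N$, every non-zero $p \in \B \cap N$ is compatible with an $N$-generic member of $Y$. A \emph{core} of $\B$ is a small subalgebra $\A$ which forces that $\B / \dot G_\A$ is c.c.c.
\end{defn}

\begin{lemma} \label{core}
A narrow algebra $\B$ is proper, is $\lambda$-c.c., and has a core. If $\A$ is a core of $\B$ and $N$ is a model containing $\A$ and $\B$, then $g(N,\B) = g(N,\A)$.
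\end{lemma}

\begin{proof}
Let $Y$ witness narrowness. Properness is immediate. If $\Dcal$ is a maximal antichain, then each member of $\Dcal$ is compatible with some $m \in Y$ which is generic for a model containing $\Dcal$, and any such $m$ is compatible with only countably many members of $\Dcal$. So $|\Dcal| \le |Y| + \omega$. As $\lambda$ is inaccessible, it follows that the subalgebra $\A$ generated by $Y$ is small.

Suppose that some non-zero $a \in \A$ forces that $\langle \dot d_\xi : \xi < \omega_1 \rangle$ is an antichain of the quotient. Choose a model $N$ containing these objects and an $N$-generic $m \in Y$ compatible with $a$. Since $a \wedge m \in \A$, there is a generic filter $G$ on $\B$ containing $a \wedge m$ and the value of $\dot d_{\delta_N}$. Then $\delta_N$ is definable in $N[G]$, which contradicts the genericity of $m$. So $\A$ is a core.

Now let $\A \in N$ be any core. Clearly $g(N,\B) \le g(N,\A)$. Suppose that $g(N,\A) \in G$ and $\Dcal \in N$ is a maximal antichain of $\B$. The members of $\Dcal$ which are non-zero in the quotient by $G \cap \A$ form a countable set in $N[G \cap \A]$, so they lie in $N[G \cap \A] \cap V = N$. Hence $G$ meets $\Dcal \cap N$.
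\end{proof}

\begin{defn}
Let $\B$ be a subalgebra of $\B'$, with projection $\pi(p) = \bigwedge \{ b \in \B : p \le b \}$. We say that $\B'$ is \emph{proper over} $\B$ if for club many models $N$ and all $p \in \B' \cap N$,
\begin{equation} \label{over}
\pi(p \wedge g(N,\B')) = \pi(p) \wedge g(N,\B).
\end{equation}
\end{defn}

The inequality $\le$ in \eqref{over} is automatic, and by \eqref{sup} it suffices to check the other one for $p$ in a dense set belonging to $N$. The requirement on $N$ depends only on $N \cap (\B' \cup \Pcal(\B'))$. So if it holds for club many models, then it holds for every model containing $\B$ and $\B'$. The relation ``proper over'' is transitive. We often use the identity $\pi(p \wedge b) = \pi(p) \wedge b$ for $b \in \B$.

\begin{thm}[Iteration] \label{iteration}
Suppose that $\Phi$ assigns to each $\nu < \lambda$ and each narrow algebra $\B$ of size at most $\kappa$ a narrow algebra $\Phi(\nu,\B)$ of size at most $\kappa$ which is proper over $\B$. Then there is a sequence of algebras $\langle \B_\alpha : \alpha \le \lambda \rangle$, each a subalgebra of the later ones, such that:
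\begin{enumerate}
\item[(a)] $\B_0$ is trivial and $\B_{\nu+1} = \Phi(\nu,\B_\nu)$;
\item[(b)] for $\alpha < \lambda$, $\B_\alpha$ is narrow, has size at most $\kappa$, and is proper over each earlier algebra;
\item[(c)] $\B_\lambda = \bigcup_{\alpha < \lambda} \B_\alpha$ is proper and $\lambda$-c.c.;
\item[(d)] $\B_\lambda$ forces that every element of $H(\theta)$ belongs to some $Z \prec H(\theta)$ with $Z \cap \omega_1$ countable and $Z \cap \lambda$ uncountable.
\end{enumerate}
\end{thm}

The proof occupies the next two sections. We choose a core $\A_\beta$ of each $\B_\beta$ along the way, and write $\pi_\beta$ for the projection to $\B_\beta$. Only limit stages need attention, so suppose that $\alpha \le \lambda$ is a limit ordinal and the algebras have been constructed below $\alpha$. For $\gamma < \alpha$ and any set $M$, define
$$
g_\gamma(M) = g(M,\A_\gamma), \qquad \Lambda_\gamma = \omega_1 \cup \bigcup_{\beta \le \gamma} (\A_\beta \cup \Pcal(\A_\beta)).
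$$
Note that $\Lambda_\gamma$ is small.

\begin{defn}
Let $\beta < \gamma < \alpha$ and $r \in \B_\gamma$. A set $M$ \emph{respects} $(r,\beta,\gamma)$ if for all $u \in M \cap \A_\gamma$,
$$
\pi_\beta(r \wedge u \wedge g_\gamma(M)) = \pi_\beta(r \wedge u) \wedge g_\beta(M).
$$
\end{defn}

This property depends only on $M \cap \Lambda_\gamma$. By Lemma \ref{core} and \eqref{over}, it holds for every model containing $r$ and the four algebras involved. Consequently, for any small $H \supseteq \Lambda_\gamma$, club many countable subsets of $H$ respect $(r,\beta,\gamma)$.

\begin{defn}
A \emph{thread at $\alpha$} is a sequence $t = \langle t_\beta : \beta \in I \rangle$, where $I$ is cofinal in $\alpha$, $0 \ne t_\beta \in \A_\beta$, and $\pi_\beta(t_\gamma) = t_\beta$ for all $\beta < \gamma$ in $I$. The \emph{trivial thread} has domain $\alpha$ and constant value $1$.
\end{defn}

For $\alpha < \lambda$ the set of threads is small. In each case below, $\B_\alpha$ is the completion of a poset $\p$ with order preserving maps $q \mapsto q[\beta] \in \B_\beta \setminus \{0\}$, for $\beta < \alpha$, such that:
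\begin{itemize}
\item $\pi_\beta(q[\gamma]) = q[\beta]$ for $\beta < \gamma$;
\item if $0 \ne b \le q[\beta]$ and $b \in \B_\beta$, then $q'[\beta] \le b$ for some $q' \le q$;
\item some $q$ satisfies $q[\beta] = 1$ for all $\beta$.
\end{itemize}
Then the maps $b \mapsto \bigvee \{ q : q[\beta] \le b \}$ are complete embeddings which agree with each other. We treat them as inclusions, so that $\pi_\beta(q) = q[\beta]$. The poset $\p$ always has size at most $\kappa$. So once it is known to be $\lambda$-c.c., we have $|\B_\alpha| \le \kappa^{<\lambda} = \kappa$.

\section{Limits of Countable Cofinality} \label{countable}

Assume that $\mathrm{cf}(\alpha) = \omega$. Fix a small set $H \supseteq \bigcup_{\gamma < \alpha} \Lambda_\gamma$ which contains all of its countable subsets as elements.

\begin{defn}
A \emph{frame at $\alpha$} is a pair $\tau = (t,\Ccal)$, where $t$ is a thread at $\alpha$ with countable domain $I$, and $\Ccal$ is a club of countable subsets of $H$, such that for all $M \in \Ccal$ and $\beta < \gamma$ in $I$:
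\begin{enumerate}
\item $t_\gamma \in M$, and $M \cap \A_\gamma$ is closed under finite meets;
\item $M$ respects $(1,\beta,\gamma)$.
\end{enumerate}
For $M, M' \in \Ccal$, write $M < M'$ if $M \cup \{ M \} \cup \{ g_\gamma(M) : \gamma \in I \} \subseteq M'$. For a finite $<$-chain $\Mcal \subseteq \Ccal$ and $\gamma \in I$, let $t_\gamma^\Mcal = t_\gamma \wedge \bigwedge_{M \in \Mcal} g_\gamma(M)$.
\end{defn}

The set of frames is small, and every thread with countable domain occurs in a frame.

\begin{lemma} \label{chain}
If $\beta < \gamma$ are in $I$ and every member of the finite chain $\Mcal$ respects $(r,\beta,\gamma)$, then $\pi_\beta(r \wedge t_\gamma^\Mcal) = \pi_\beta(r \wedge t_\gamma) \wedge t_\beta^\Mcal$. In particular, $\pi_\beta(t_\gamma^\Mcal) = t_\beta^\Mcal$ for every finite chain $\Mcal$.
\end{lemma}

\begin{proof}
Use induction on the size of $\Mcal$. If $M$ is its largest member, then $u = t_\gamma^{\Mcal \setminus \{ M \}}$ is in $M \cap \A_\gamma$. So $\pi_\beta(r \wedge t_\gamma^\Mcal) = \pi_\beta(r \wedge u) \wedge g_\beta(M)$.
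\end{proof}

\begin{defn}
Let $\p$ consist of all triples $q = (\tau,\Mcal,p)$, where $\tau = (t,\Ccal)$ is a frame, $\Mcal \subseteq \Ccal$ is a finite chain, and for some $\beta \in \dom(t)$, $p \in \B_\beta$ and $p \wedge t_\beta^\Mcal \ne 0$. Let $(\tau',\Mcal',p') \le (\tau,\Mcal,p)$ if $\tau' = \tau$, $\Mcal' \supseteq \Mcal$, and $p' \le p$. Write $e_\tau$ for $(\tau,\emptyset,1)$.
\end{defn}

Let $q[\beta] = \pi_\beta(p \wedge t_\gamma^\Mcal)$ for any large enough $\gamma \in \dom(t)$. By Lemma \ref{chain}, these maps are well-defined and have the three properties listed above. Let $\B_\alpha$ be the completion of $\p$.

\begin{prop} \label{countable limit}
$\B_\alpha$ is narrow and is proper over $\B_\beta$ for all $\beta < \alpha$.
\end{prop}

\begin{proof}
Let $N$ be a model containing $H$, $\p$, and the construction so far, and let $M = N \cap H$. Consider a frame $\tau = (t,\Ccal) \in N$, and let $I = \dom(t)$. Then $I \subseteq N$, $M \in \Ccal$, and $M' < M$ for all $M' \in \Ccal \cap N$. If $q_0 = (\tau,\Mcal_0,p)$ is a condition in $N$, then by the inductive hypothesis $q_1 = (\tau,\Mcal_0 \cup \{ M \},p)$ is a condition, and $q_1[\beta] = q_0[\beta] \wedge g_\beta(N)$ for all $\beta \in N \cap \alpha$. Now $q_1$ extends both $q_0$ and $(\tau,\{ M \},1)$, and the conditions of the latter form make up a small set. So both assertions follow once we show that $(\tau,\{ M \},1)$ is $N$-generic.

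Let $\Dcal \in N$ be dense in $\p$, and let $q = (\tau,\Mcal,p) \in \Dcal$ with $M \in \Mcal$. Fix $\beta \in I$ with $p \in \B_\beta$. The set $\Mcal_0$ of members of $\Mcal$ below $M$ is in $N$. Hence so is the set
$$
\{ q'[\beta] : q' = (\tau,\Mcal',p') \in \Dcal, \ \Mcal_0 \subseteq \Mcal', \ p' \in \B_\beta \}.
$$
This set contains $q[\beta]$, which is below $g_\beta(N)$. By \eqref{sup}, there is such a $q' \in N$ with $q[\beta] \wedge q'[\beta] \ne 0$. Every member of $\Mcal'$ is below $M$, so $\Mcal \cup \Mcal'$ is a chain. Also $p \wedge p' \wedge t_\beta^{\Mcal \cup \Mcal'} = q[\beta] \wedge q'[\beta]$. So $(\tau,\Mcal \cup \Mcal',p \wedge p')$ is a common extension of $q$ and $q'$.
\end{proof}

\section{Limits of Uncountable Cofinality} \label{uncountable}

Assume that $\alpha \le \lambda$ has uncountable cofinality. For a thread $t$ at $\alpha$, let $\p^t$ be the set of all $p \in \bigcup_{\beta < \alpha} \B_\beta$ such that $p \wedge t_\gamma \ne 0$ for all $\gamma \in \dom(t)$, with the inherited order. Let $p[\beta] = \pi_\beta(p \wedge t_\gamma)$ for any large enough $\gamma \in \dom(t)$. Generic conditions for $\p^t$ are supplied by frames at earlier stages.

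\begin{lemma} \label{frame generic}
Assume the following:
\begin{enumerate}
\item $N$ is a model containing $t$ and the construction below $\alpha$, $\rho = \sup(N \cap \alpha)$, and $J = N \cap \dom(t)$;
\item $\tau = (s,\Ccal)$ is a frame at $\rho$ with $\dom(s) = J$, and $s_\beta \le g_\beta(N)$ for all $\beta \in J$;
\item for all $\beta < \gamma$ in $J$ and all $r \le t_\gamma$ in $N \cap \B_\gamma$, $\pi_\beta(r \wedge s_\gamma) = \pi_\beta(r) \wedge s_\beta$ and every member of $\Ccal$ respects $(r,\beta,\gamma)$;
\item $e_\tau \le \pi_\rho(t_\gamma)$ for some (equivalently, every) $\gamma \in \dom(t) \setminus \rho$.
\end{enumerate}
Then $e_\tau$ is an $N$-generic condition in $\p^t$.
\end{lemma}

\begin{proof}
By (4), $e_\tau \in \p^t$ and $s_\beta \le t_\beta$ for $\beta \in J$. Let $\Dcal \in N$ be dense in $\p^t$ and let $p \le e_\tau$ be in $\p^t$. Since $p[\rho] \le e_\tau$, there is a condition $q = (\tau,\Mcal,b)$ of the poset at stage $\rho$ which is below $p[\rho]$. Fix $\beta \in J$ with $b \in \B_\beta$. The set $\{ d[\beta] : d \in \Dcal \}$ is in $N$ and has supremum $t_\beta$, and $q[\beta] \le t_\beta \wedge g_\beta(N)$. So by \eqref{sup} there is $d \in \Dcal \cap N$ with $d[\beta] \wedge q[\beta] \ne 0$. Choose $\gamma > \beta$ in $J$ with $d \in \B_\gamma$, and let $r = d \wedge t_\gamma$. By Lemma \ref{chain} and (3),
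$$
\pi_\beta(r \wedge q[\gamma]) = b \wedge \pi_\beta(r \wedge s_\gamma) \wedge s_\beta^\Mcal = d[\beta] \wedge q[\beta] \ne 0.
$$
Thus $d \wedge q \ne 0$ in $\B_\rho$, and hence $d \wedge p[\rho] \ne 0$. This means that $d \wedge p \in \p^t$.
\end{proof}

For $N$ as in (1), let $t^N = \langle t_\beta \wedge g_\beta(N) : \beta \in J \rangle$. By the inductive hypothesis, $t^N$ is a thread at $\rho$, and $(t^N,\Ccal)$ is a frame satisfying (2) and (3) for every thin enough club $\Ccal$.

\begin{defn}
A thread $t$ at $\alpha$ is \emph{acceptable} if for club many models $N$, some frame of the form $(t^N,\Ccal)$ satisfies (1)--(4). If $\mathrm{cf}(\alpha) = \omega_1$, let $\B_\alpha$ be the completion of the disjoint sum of the posets $\p^t$ for acceptable $t$. If $\mathrm{cf}(\alpha) > \omega_1$, use only the trivial thread, so that $\B_\alpha$ is the completion of the direct limit.
\end{defn}

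The trivial thread is acceptable, since (4) is vacuous for it.

\begin{prop} \label{uncountable limit}
$\B_\alpha$ is proper, and is proper over $\B_\beta$ for all $\beta < \alpha$. If $\alpha < \lambda$, then $\B_\alpha$ is narrow.
\end{prop}

\begin{proof}
For club many $N$, each acceptable $t \in N$ has a frame $\tau = (t^N,\Ccal)$ as in the definition. By Lemma \ref{frame generic}, $e_\tau$ is $N$-generic in the summand $\p^t$. Let $p \in \p^t \cap N$. For all large $\gamma \in N \cap \dom(t)$, we have $\pi_\gamma(p \wedge e_\tau) = p \wedge t_\gamma \wedge g_\gamma(N) \ne 0$. By (4), $p \wedge e_\tau \in \p^t$, and $(p \wedge e_\tau)[\beta] = p[\beta] \wedge g_\beta(N)$ for all $\beta \in N \cap \alpha$. Finally, if $\alpha < \lambda$ then the set of all possible pairs $(t,\tau)$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iteration}]
Statements (a) and (b) and the properness of $\B_\lambda$ follow from Propositions \ref{countable limit} and \ref{uncountable limit}. Each $\B_\alpha$ for $\alpha < \lambda$ is $\lambda$-c.c., and direct limits are taken at $\lambda$ and at a stationary set of stages below it. So $\B_\lambda$ is $\lambda$-c.c.\ by the usual pressing down argument (\cite[Th.\ 16.30]{jech}), and therefore it is the union of the earlier algebras.

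For (d), let $p \in \B_\lambda$ be non-zero and let $\dot x \in H(\theta)$ be a name. Let $N_0$ be a model containing $p$, $\dot x$, the whole construction, and a normal measure $\mu$ on $\lambda$. We use the standard end-extension construction. Define a continuous chain of models $\langle N_\zeta : \zeta < \omega_1 \rangle$ by choosing $\alpha_\zeta \in \bigcap (\mu \cap N_\zeta)$ and letting $N_{\zeta+1} = \{ f(\alpha_\zeta) : f \in N_\zeta, \ \dom(f) = \lambda \}$. Then $\alpha_\zeta$ is inaccessible, $N_{\zeta+1} \cap \alpha_\zeta = N_\zeta \cap \lambda$, and $N_{\zeta+1} \cap Y = N_\zeta \cap Y$ for every small $Y \in N_\zeta$.

Let $Z = \bigcup_\zeta N_\zeta$ and $\alpha = \sup(Z \cap \lambda)$, so that $\mathrm{cf}(\alpha) = \omega_1$. For $\beta \in Z \cap \lambda$ let $t_\beta = g_\beta(Z)$. This is equal to $g_\beta(N_\zeta)$ whenever $\beta \in N_\zeta$, so $t$ is a thread at $\alpha$. We claim that $t$ is acceptable.

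Let $N$ be a model containing $\langle N_\zeta : \zeta < \omega_1 \rangle$, and let $\zeta = \delta_N$. Then $N \cap Z = N_\zeta$. So $J = N \cap \dom(t)$ is equal to $N_{\zeta+1} \cap \alpha_\zeta$, and its supremum is $\rho = \sup(N \cap \alpha)$. Choose a frame $\tau = (t^N,\Ccal)$ such that the members of $\Ccal$ respect $(r,\beta,\gamma)$ for all $\beta < \gamma$ in $J$ and all $r \in \B_\gamma \cap (N \cup N_{\zeta+1})$. Only (4) needs to be verified.

To do so, we apply Lemma \ref{frame generic} to the same frame $\tau$, the model $N_{\zeta+1}$, and the trivial thread at $\alpha_\zeta$. All hypotheses are clear except for the equation in (3). Let $\beta < \gamma$ be in $J$ and $r \in N_{\zeta+1} \cap \B_\gamma$. In $N_{\zeta+1}$ there is a club of countable subsets of $\Lambda_\gamma$ which respect $(r,\beta,\gamma)$. This club belongs to the small set $\Pcal(\Pcal(\Lambda_\gamma)) \in N_\zeta$, so it is in $N_\zeta \subseteq N$. Hence $N$ respects $(r,\beta,\gamma)$. Since $t_\gamma \in N \cap \A_\gamma$ and $t_\gamma = g_\gamma(N_{\zeta+1})$,
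$$
\pi_\beta(r \wedge t_\gamma \wedge g_\gamma(N)) = \pi_\beta(r \wedge t_\gamma) \wedge g_\beta(N) = \pi_\beta(r) \wedge t_\beta \wedge g_\beta(N),
$$
as required. So $e_\tau$ is $N_{\zeta+1}$-generic in $\B_{\alpha_\zeta}$. That is, $e_\tau \le t_{\alpha_\zeta}$, which gives (4) for $t$ and proves the claim.

Since $p \in N_0$, we have $p \in \p^t$. Let $G$ be a generic filter on $\B_\lambda$ containing the condition $p$ of the summand $\p^t$ of $\B_\alpha$. Then $G$ contains $p$ and every $t_\beta$. A maximal antichain $\Dcal \in N_\zeta$ of $\B_\lambda$ is contained in $\B_\beta$ for some $\beta \in N_\zeta$, so $G$ meets $\Dcal \cap N_\zeta$. It follows that $Z[G]$ has the same ordinals as $Z$. So $Z[G]$ witnesses (d) for $\dot x^G$.
\end{proof}

\section{The Club Poset} \label{club}

We turn to successor steps. Fix $\nu < \lambda$ and a narrow algebra $\B$ of size at most $\kappa$. Since $\B$ is c.c.c.\ over a core, there is a small set $\Gamma$ of names for club subsets of $\omega_1$ such that every club in the extension includes the value of a member of $\Gamma$. Fix a small set $H \supseteq \Gamma \cup \omega_1 \cup \nu$ which contains all of its countable subsets as elements. Let $G$ be generic on $\B$ and work in $W = V[G]$. Note that $2^{\omega_1} \le \kappa$ in $W$.

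\begin{defn}
A \emph{node} is a countable set $M \subseteq H$ in $V$ such that $\delta_M$ is a limit ordinal and every finite intersection of the sets $\dot D^G \cap \delta_M$, for $\dot D \in \Gamma \cap M$, is unbounded in $\delta_M$. We call $\delta_M$ the \emph{height} of $M$. For nodes, $M < M'$ means that $M \cup \{ M, \delta_M \} \subseteq M'$.
\end{defn}

For each node $M$, choose a family $\Ocal_M$ of open subsets of $\delta_M$ which is maximal subject to the following requirement: the filter $\Fcal_M$ on $\delta_M$ generated by $\Ocal_M$ and the sets $\dot D^G \cap \delta_M$, for $\dot D \in \Gamma \cap M$, consists of unbounded sets. Then $\Ocal_M$ is closed under finite intersections and contains all co-bounded open sets. If $B$ is closed in $\delta_M$ and $\delta_M \setminus B \notin \Ocal_M$, then by maximality some member of $\Fcal_M$ is contained in $B$. So $\Fcal_M$ contains either $B$ or its complement.

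\begin{defn}
Let $\q$ consist of all functions $q$ whose domain is a finite chain of nodes, such that $q(M) \in \Fcal_M$ for all $M \in \dom(q)$. Let $q' \le q$ if:
\begin{enumerate}
\item $\dom(q) \subseteq \dom(q')$, and $q'(M) \subseteq q(M)$ for all $M \in \dom(q)$;
\item if $M' \in \dom(q') \setminus \dom(q)$ and $M$ is the least node of $q$ above $M'$, then $q'(M') \cup \{ \delta_{M'} \} \subseteq q(M)$.
\end{enumerate}
Let $E$ denote the set of heights of nodes which occur in the generic filter on $\q$.
\end{defn}

A \emph{good model} is a set $N = N'[G]$ containing $\q$, $H$, and $\Gamma$, where $N'$ is a model in $V$ and $G$ is $N'$-generic. As $\B$ is proper, every member of $H(\theta)^W$ belongs to a good model. If $N$ is good, then $N \cap H$ is a node which is above every node in $N$. So any $q \in \q \cap N$ has an extension with $N \cap H$ in its domain. Moreover, every club in $N$ includes $\dot D^G$ for some $\dot D \in \Gamma \cap N$. Such a club therefore meets every member of $\Ocal_{N \cap H}$, and contains the height of every node which includes $N \cap H$.

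\begin{lemma} \label{generic club}
If $q \in \q$ has no node with height in $(\xi,\eta]$, then some extension of $q$ forces that $E \cap (\xi,\eta] = \emptyset$. In addition, $\q$ forces:
\begin{enumerate}
\item $E$ is a club subset of $\omega_1^W$, and every club in $W$ includes a tail of $E$;
\item if $\delta \in E$ and $B \in W$ is closed in $\delta$, then for some $\gamma < \delta$, $E \cap (\gamma,\delta)$ is contained in $B$ or disjoint from it;
\item $|\nu| \le \omega_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, add a top node of height above $\eta$, and then remove $\eta + 1$ from $q(M)$ as a subset, where $M$ is the least node of height above $\eta$. It follows that $E$ is closed. By density, every member of $H$ belongs to a node in the generic chain, which gives the rest of (1) and also (3). For (2), let $M$ be the node of height $\delta$, and shrink $q(M)$ to a subset of $B$ or of its complement.
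\end{proof}

\section{Copying Conditions} \label{copying}

A single argument shows that $\q$ has generic conditions and underlies all of our proofs of the countable chain condition in $W[E]$. Throughout this section, assume the following:
\begin{itemize}
\item $\dot \Acal$ is a $\q$-name for a subset of $H(\kappa^+)^W$;
\item $N$ is a good model containing $\dot \Acal$ and any other relevant parameters;
\item $q \in \q$, $M = N \cap H$ is a node of $q$, and $q$ forces that $r \in \dot \Acal$.
\end{itemize}
Let $\delta_0 < \dots < \delta_k$ be the heights of the nodes of $q$ from $M$ upwards. Let $\delta_{-1}$ be the largest height of a node of $q$ below $M$, or $0$ if there is none. Fix $O \in \Ocal_M$ and a finite $\Gamma_0 \subseteq \Gamma \cap M$ such that $O \cap D_0 \subseteq q(M)$, where $D_0 = \bigcap \{ \dot D^G : \dot D \in \Gamma_0 \}$.

\begin{defn}
A \emph{copy} is a pair $(\vec \xi,r')$ for which there is a condition $q'$ forcing $r' \in \dot \Acal$, whose nodes are those of $q$ below $M$ followed by $k+1$ nodes which include $\Gamma_0$ and have heights $\xi_0 < \dots < \xi_k$. We let $\xi_{-1} = \delta_{-1}$.
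\end{defn}

The set of copies is in $N$ and contains $(\vec \delta,r)$. In applications we often discard the copies which fail to share some property of $(\vec \delta,r)$ expressible with parameters in $N$. The remaining set is still in $N$ and still contains $(\vec \delta,r)$. In particular, it has members with $\xi_0$ arbitrarily large.

\begin{lemma}[Copying] \label{copy}
For every $z \in N \cap H(\chi)$ there are a countable $P \prec H(\chi)$ with $z \in P \in N$ and an ordinal $\epsilon < \delta_P$ with the following property. If $(\vec \xi,r') \in P$ is a copy with $\xi_0 > \epsilon$, and $\gamma_i < \xi_i$ for $i \le k$, then some extension of $q$ forces that $r' \in \dot \Acal$ and that for all $i \le k$,
$$
\xi_i \in E \quad \text{and} \quad E \cap (\xi_{i-1},\gamma_i] = \emptyset.
$$
\end{lemma}

\begin{proof}
The heights of countable elementary submodels of $H(\chi)$ containing $z$ include a club in $N$. So we can choose $P \in N$ with $\delta_P \in O$, and then $\epsilon < \delta_P$ with $(\epsilon,\delta_P] \subseteq O$. Given a copy as in the statement, fix a witness $q' \in N$, with top nodes $M_0' < \dots < M_k'$. These nodes are below $M$. Define $q^*$ on $\dom(q) \cup \dom(q')$ as follows. On the common nodes intersect the two values, from $M$ upwards follow $q$, and let
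$$
q^*(M_i') = (q'(M_i') \cap O \cap D_0) \setminus (\gamma_i + 1).
$$
This set is in $\Fcal_{M_i'}$, because $O$ includes a tail of $\xi_i$ and $\Gamma_0 \subseteq M_i'$. Also $\xi_i \in O \cap D_0 \subseteq q(M)$. So $q^*$ extends both $q$ and $q'$, and it forces what is required.
\end{proof}

\begin{prop} \label{successor}
If $N$ is a good model, then any condition in $\q$ with $N \cap H$ as a node is $N$-generic. If $\B * \dot \q$ forces that $\dot \p$ is a c.c.c.\ poset of size at most $\kappa$, then the completion of $\B * \dot \q * \dot \p$ is narrow, is proper over $\B$, and has size at most $\kappa$.
\end{prop}

\begin{proof}
Given a maximal antichain $\Dcal \in N$ of $\q$, let $\dot \Acal$ name its intersection with the generic filter. If $q$ has $N \cap H$ as a node and forces $r \in \dot \Acal$, then by Lemma \ref{copy} an extension of $q$ forces $r' \in \dot \Acal$ for some $r' \in N$. So $r = r' \in N$.

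For the second statement work in $V$. Let $\A$ be a core of $\B$ and let $N$ be a model containing all of these objects. Let $m$ be the meet of $g(N,\A)$ with the Boolean value of the statement that $N \cap H$ is in the generic chain. Then $m$ is $N$-generic, by Lemma \ref{core}, the first statement, and the fact that $\dot \p$ is c.c.c. If $p = (b,\dot q,\dot r) \in N$, then $g(N,\B)$ forces that $N \cap H$ can be added to $\dot q$ as a top node. So $p \wedge m$ projects onto $b \wedge g(N,\B)$. Finally, $m$ is determined by a member of $\A$ and a member of $H$, so it ranges over a small set. The bound on the size follows from $\kappa^{<\lambda} = \kappa$.
\end{proof}

\begin{lemma} \label{ccc}
Let $\dot \p$ be a $\q$-name for a poset whose conditions lie in $H(\kappa^+)^W$. Suppose that whenever $\dot \Acal$ names an antichain of $\dot \p$, and $N$, $q$, and $r$ are as above, Lemma \ref{copy} can be applied so that the resulting extension of $q$ forces that $r$ and $r'$ are compatible. Then $\dot \p$ is forced to be c.c.c.
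\end{lemma}

\begin{proof}
In this situation $r = r' \in N$. So any condition with $N \cap H$ as a node forces that $\dot \Acal \subseteq N$, and the conditions having such a node for some good $N$ are dense.
\end{proof}

We choose copies one height at a time. For $i \le k$, let
$$
N_i = \{ f(\xi) : f \in N, \ \dom(f) = \omega_1, \ \xi < \delta_i \}.
$$
Since $\delta_i$ belongs to every club in $N$, we have $N \subseteq N_i \prec H(\theta)$ and $N_i \cap \omega_1 = \delta_i$. A \emph{piece} is a pair $(\xi,y)$ with $\xi < \omega_1$ and $y \in H(\kappa^+)$, and $\xi$ is its \emph{height}. A set of pieces is \emph{unbounded} if its set of heights is. Suppose that a function in $N$ assigns to each copy $(\vec \xi,r')$ a sequence of pieces with heights $\xi_0,\dots,\xi_k$. Let $(b_0,\dots,b_k)$ be the sequence assigned to $(\vec \delta,r)$, and suppose that $b_j \in N_i$ for $j < i$.

\begin{defn}
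A set $R$ of pieces, not necessarily in $N$, is a \emph{test for $i$} if for every set of pieces $Z \in N_i$ with $b_i \in Z$, there is $U \in N$ such that $U \subseteq R$ and $Z \cap U$ is unbounded.
\end{defn}

\begin{lemma}[Branching] \label{branching}
Suppose that finitely many tests are given for each $i \le k$. Then there are a set $\Tcal \in N$ of sequences of pieces, and a subset $U_R \in N$ of each given test $R$, such that:
\begin{enumerate}
\item $\emptyset \in \Tcal$, and each member of $\Tcal$ of length $k+1$ is assigned to a copy;
\item if $s \in \Tcal$ has length $i \le k$, then $\{ c : s^\frown c \in \Tcal \}$ is unbounded, and so is its intersection with $U_R$ for each given test $R$ for $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Tcal_{k+1}$ be the set of assigned sequences. Suppose that $\Tcal_{i+1} \in N$ contains $(b_0,\dots,b_i)$. The set $Z = \{ c : (b_0,\dots,b_{i-1},c) \in \Tcal_{i+1} \}$ is in $N_i$ and contains $b_i$, so it is unbounded. Choose the sets $U_R$ for this $Z$. Let $\Tcal_i$ consist of all $s$ of length $i$ for which $\{ c : s^\frown c \in \Tcal_{i+1} \}$ is as described in (2). Then $\Tcal_i \in N$ and $(b_0,\dots,b_{i-1}) \in \Tcal_i$. Let $\Tcal = \bigcup_i \Tcal_i$.
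\end{proof}

We always apply Lemma \ref{copy} with $P$ containing the set of copies, the assignment, $\Tcal$, the sets $U_R$, and the parameters defining the poset at hand. Then a path through $\Tcal$ can be chosen step by step inside $P$, with heights above $\epsilon$, and any such path is assigned to a copy in $P$.

\section{Closed Sets of Colorings} \label{closed}

This section does not involve forcing. For an $\omega_1$-tree $T$, let $\Omega(T) = \bigcup_{\xi < \omega_1} {}^{T_\xi}2$. The members of ${}^{T_\xi}2$ are the \emph{points of level $\xi$}. A \emph{pattern at level $\delta$} is a finite partial function $\sigma$ from $T_\delta$ to $2$. A point $c$ of level $\xi \le \delta$ \emph{fits} $\sigma$ if $c(t \res \xi) = \sigma(t)$ for all $t \in \dom(\sigma)$. Give $\Omega(T)$ the topology whose basic open sets consist of the points with level in $(\gamma,\delta]$ which fit $\sigma$, where $-1 \le \gamma < \delta$ and $\sigma$ is a pattern at level $\delta$. These sets are clopen. The points of level at most $\delta$ form a second countable Hausdorff space in which every sequence has a convergent subsequence, by diagonalization. So they form a compact metrizable space.

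For $F \subseteq \Omega(T)$, let $F_\xi$ be the set of its points of level $\xi$, and let $\supp(F) = \{ \xi : F_\xi \ne \emptyset \}$. We call $F$ a \emph{system} if it is closed and its support is unbounded, in which case its support is a club. Let $F'$ be the set of limits of sequences from $F$ with strictly increasing levels. If $\supp(F)$ is unbounded, then $F'$ is a system. The \emph{product} of finitely many systems is formed level by level, and is a system over the disjoint union of their trees.

\begin{defn}
Let $F$ be a system.
\begin{enumerate}
\item $F$ is \emph{continuous} if whenever a point of $F_\delta$ fits a pattern $\sigma$ at level $\delta$, there is $\gamma < \delta$ such that for all $\xi \in \supp(F) \cap (\gamma,\delta)$, a point of $F_\xi$ fits $\sigma$.
\item $F$ is \emph{minimal} if for every system $J \subseteq F$, $J_\xi = F_\xi$ for club many $\xi$.
\item $F$ is a \emph{section} if it has at most one point of each level.
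\end{enumerate}
\end{defn}

Products of continuous systems are continuous, and sections are continuous by compactness. For a section $x$, we write $x_\xi$ for its point of level $\xi$.

A system $F$ is determined by the set of pairs $(\delta,\sigma)$ such that a point of $F_\delta$ fits $\sigma$. This set has size $\omega_1$, and we use it to reinterpret $F$ in other models with the same $\omega_1$. By compactness, the following are absolute: being a system, continuity, and inclusions between the levels of systems, of their products, and of their projections.

\begin{lemma} \label{nonminimal}
If $F$ is a continuous system and $J \subseteq F$ is closed, then $\{ \xi \in \supp(F) : J_\xi = F_\xi \}$ is closed. Hence $F$ fails to be minimal iff there is a system $J \subseteq F$ with $J_\xi \ne F_\xi$ for all large $\xi \in \supp(F)$. This failure persists in outer models with the same $\omega_1$.
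\end{lemma}

\begin{proof}
If $\delta$ is a limit point of the displayed set, then by continuity every neighborhood of a point of $F_\delta$ meets $J$.
\end{proof}

A \emph{maximal filter of systems} is a family of closed subsets of $\Omega(T)$ which is maximal with the property that all of its finite intersections have unbounded support.

\begin{prop} \label{principal}
Assume Measuring and Chang's Conjecture. Then every maximal filter of systems $\Hcal$ contains a continuous minimal system.
\end{prop}

\begin{proof}
By maximality, $\Hcal$ is closed under finite intersections and contains any closed set whose intersection with each member of $\Hcal$ has unbounded support. It follows that $\Hcal$ is closed under restrictions to clubs of levels and under the operation $F \mapsto F'$. Also, if $F^i \in \Hcal$ for $i < \omega_1$, then by compactness $\Hcal$ contains the closed set whose level $\xi$ is $\bigcap_{i < \xi} F^i_\xi$.

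We first show that every $F \in \Hcal$ includes a continuous member of $\Hcal$. For a pattern $\sigma$ at level $\delta$, the set $B_{\delta,\sigma}$ of all $\xi < \delta$ such that a point of $F_\xi$ fits $\sigma$ is closed in $\delta$. Let $D$ be a club given by Measuring for these sets, and let $J = (\bigcup_{\xi \in D} F_\xi)'$. Then $J \subseteq F$ is in $\Hcal$, and $\supp(J)$ consists of limit points of $D$. If a point of $J_\delta$ fits $\sigma$, then $B_{\delta,\sigma} \cap D$ is cofinal in $\delta$, so $D \cap (\gamma,\delta) \subseteq B_{\delta,\sigma}$ for some $\gamma < \delta$. By compactness, for each limit point $\xi$ of $D$ in $(\gamma,\delta)$, a point of $J_\xi$ fits $\sigma$. So $J$ is continuous.

Next, suppose that $F \in \Hcal$ is continuous and not minimal, and let $J$ be as in Lemma \ref{nonminimal}. Either $J \in \Hcal$, or some subset of $F$ in $\Hcal$ is disjoint from $J$. In both cases, some member of $\Hcal$ is strictly smaller than $F$ on club many levels.

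So if the proposition fails, then by recursion we obtain $F^j \in \Hcal$ for $j < \omega_2$ such that whenever $i < j$, $F^j_\xi \subsetneq F^i_\xi$ for club many $\xi$. Let $Z \prec H(\theta)$ contain this sequence, with $\delta = Z \cap \omega_1$ countable and $Z \cap \omega_2$ uncountable. Then $\delta$ belongs to every club in $Z$. So $\langle F^j_\delta : j \in Z \cap \omega_2 \rangle$ is an uncountable strictly decreasing well-ordered sequence of closed subsets of a second countable space, which is impossible.
\end{proof}

\section{Adding Sections} \label{sections}

We return to the models $W$ and $W[E]$.

\begin{defn}
For a continuous system $F \in W$, define $\p(F)$ in $W[E]$ as follows. A \emph{requirement} is a triple $(\gamma,\delta,\sigma)$, where $\gamma < \delta \in E \cap \supp(F)$ and $\sigma$ is a pattern at level $\delta$. It is \emph{active} at the ordinals in $(\gamma,\delta]$. A condition is a finite set of requirements such that for every $\zeta \in E \cap \supp(F)$, some point of $F_\zeta$ fits the patterns of all those active at $\zeta$. The order is reverse inclusion.
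\end{defn}

\begin{lemma}
$\p(F)$ adds a section $x \subseteq F$ with support $E \cap \supp(F)$.
\end{lemma}

\begin{proof}
Let $r$ be a condition, $\delta \in E \cap \supp(F)$, and $t$ an element of the tree of height $\delta$. Choose $c \in F_\delta$ which fits the requirements of $r$ active at $\delta$. Let $\sigma$ be the restriction of $c$ to $t$ and the projections to level $\delta$ of the domains of their patterns. Choose $\gamma < \delta$ which witnesses continuity for $\sigma$ and is so large that any requirement of $r$ active somewhere in $(\gamma,\delta]$ is active at $\delta$. Then $r \cup \{ (\gamma,\delta,\sigma) \}$ is a condition. So the generic patterns at level $\delta$ define a point $x_\delta \in F_\delta$. The map $\delta \mapsto x_\delta$ obeys all generic requirements, so it is continuous, and its range is a section.
\end{proof}

\begin{lemma} \label{section ccc}
If $F^1,\dots,F^n$ are continuous systems in $W$ whose product $F$ is minimal in $W$, then $\prod_j \p(F^j)$ is c.c.c.\ in $W[E]$.
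\end{lemma}

\begin{proof}
We use Lemma \ref{ccc} and its notation. By Lemma \ref{generic club}, the level of each requirement in $r$ is the height of a node of $q$, and similarly for copies. Each of $\delta_0,\dots,\delta_k$ is in $\supp(F)$. Projecting the requirements of $r$ active at $\delta_i$ gives a pattern $\sigma_i$ at level $\delta_i$ of the disjoint union of the trees, and a point of $F_{\delta_i}$ fits $\sigma_i$. Keep only the copies for which the analogous patterns $\sigma_i'$ are fitted by points of $F_{\xi_i}$, and for which $r'$ makes the same demands as $r$ on the levels up to $\delta_{-1}$. These demands are described by a finite object in $N$. Assign to a copy the pieces $(\xi_i,\sigma_i')$, and take $\Tcal$ from Lemma \ref{branching}, with no tests. Choose $P$ so that it also contains an ordinal witnessing the continuity of $F$ for $\sigma_0$. Then a point of $F_{\delta_P}$ fits $\sigma_0$.

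We claim that every $s \in \Tcal \cap P$ of length at most $k$ extends in $\Tcal$ by a piece $(\xi,\sigma') \in P$ such that $\xi > \epsilon$ and a point of $F_\xi$ fits both $\sigma'$ and $\sigma_0$. Working in $P$, choose for each piece $(\xi,\sigma')$ extending $s$ a point of $F_\xi$ which fits $\sigma'$. Let $S$ be the set of chosen points. Then $S' \subseteq F$ is a system in $P$, so $S'_{\delta_P} = F_{\delta_P}$ by minimality. Hence some point of $S$ with level in $(\epsilon,\delta_P)$ fits $\sigma_0$. The corresponding piece is in $P$, because the levels of the trees are countable. This proves the claim.

Applying the claim $k+1$ times gives a copy $(\vec \xi,r') \in P$. By the continuity of the factors, choose $\gamma_i$ with $\xi_{i-1} \le \gamma_i < \xi_i$ such that for all $j$ and all $\zeta \in \supp(F^j) \cap (\gamma_i,\xi_i]$, a point of $F^j_\zeta$ fits the parts of both $\sigma_i'$ and $\sigma_0$ in the $j$th tree. The extension of $q$ given by Lemma \ref{copy} forces that the coordinatewise union of $r$ and $r'$ is a condition. For let $\zeta \in E$. If $\zeta \le \delta_{-1}$, then $r$ and $r'$ make the same demands at $\zeta$. If $\zeta > \xi_k$, then $r'$ makes none. Otherwise $\zeta \in (\gamma_i,\xi_i]$ for some $i$. In that case, each requirement of $r'$ active at $\zeta$ is active at $\xi_i$, and each requirement of $r$ active at $\zeta$ is active at $\delta_0$. So all of them are met by the choice of $\gamma_i$.
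\end{proof}

\begin{prop} \label{section step}
In $W[E]$ there is a c.c.c.\ poset of size at most $\kappa$ such that for every continuous minimal system $F$ of $W$, some condition forces that either $F$ includes a section or $F$ is not minimal.
\end{prop}

\begin{proof}
We may restrict attention to trees with underlying set $\omega_1$. In $W$, let $\Ical$ be a maximal family of continuous systems such that the product of any finitely many distinct members is minimal. By Lemma \ref{section ccc}, the finite support product of the posets $\p(F)$ for $F \in \Ical$ is c.c.c. It adds a section to each member of $\Ical$.

Let $F \notin \Ical$ be continuous and minimal. Then there is a product $F^*$ of distinct members of $\Ical$ such that $F^* \times F$ is not minimal. Fix a system $J \subseteq F^* \times F$ as in Lemma \ref{nonminimal}. Since $F^*$ is minimal, $J_\xi$ projects onto $F^*_\xi$ for club many $\xi$. So if $x$ is the generic section of $F^*$, then
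$$
J^x = \bigcup_{\xi \in \supp(x)} \{ c : (x_\xi,c) \in J_\xi \}
$$
is a system included in $F$. For club many $\xi \in E$, the closed set $J_\xi$ omits a point of $F^*_\xi \times F_\xi$. So there are patterns $\sigma_\xi$ and $\tau_\xi$, fitted by points of $F^*_\xi$ and $F_\xi$ respectively, such that no point of $J_\xi$ fits their union. By continuity, there is a condition $r_\xi$ which forces that $x_\xi$ fits $\sigma_\xi$, and hence that $J^x_\xi \ne F_\xi$. By (F5), some condition forces this to happen for stationarily many $\xi$. It forces that $F$ is not minimal.
\end{proof}

\section{Adding Club Isomorphisms} \label{isomorphisms}

Let $S$ and $T$ be normal Aronszajn trees in $W$. Fix a club $D \in W$ of limit ordinals $\delta$ such that, in both trees, every element of height less than $\delta$ has infinitely many successors of height $\delta$. In $W[E]$, let $\p(S,T)$ consist of all finite level preserving partial functions $f$ from $S \res (E \cap D)$ to $T \res (E \cap D)$ such that
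$$
x \res \zeta = y \res \zeta \iff f(x) \res \zeta = f(y) \res \zeta
$$
whenever $x, y \in \dom(f)$ and $\zeta \in E \cap D$ is at most the height of both. This is the poset of Abraham and Shelah \cite{AS}. It adds an isomorphism between $S \res (E \cap D)$ and $T \res (E \cap D)$; see \cite[Sec.\ 3]{MT} for the density argument and for related chain condition results.

\begin{prop} \label{iso step}
In $W[E]$, the finite support product of the posets $\p(S,T)$, over all pairs of normal Aronszajn trees in $W$ with underlying set $\omega_1$, is c.c.c.
\end{prop}

\begin{proof}
We apply Lemma \ref{ccc} to a finite subproduct, and work in the disjoint union of the trees involved. Let $y_1,\dots,y_n$ list the elements occurring in $r$ with height at least $\delta_0$. By Lemma \ref{generic club}, the others have height at most $\delta_{-1}$. Keep only the copies in which $r'$ is obtained from $r$ by replacing each $y_l$ by an element $y_l'$ of the same tree, with height at least $\xi_0$, such that $y_l' \res \delta_{-1} = y_l \res \delta_{-1}$.

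By (F3), in $P$ there are $n+1$ copies with $\xi_0 > \epsilon$ such that, among their sets $\{ y_1' \res \xi_0,\dots,y_n' \res \xi_0 \}$, elements of different sets are incomparable. Each $y_m$ lies above a member of at most one of these sets. So for one of these copies, $y_l' \res \xi_0 \ne y_m \res \xi_0$ for all $l$ and $m$. As the trees are Hausdorff, there is $\gamma_0 < \xi_0$ with $y_l' \res \gamma_0 \ne y_m \res \gamma_0$ for all $l$ and $m$. Apply Lemma \ref{copy} with this $\gamma_0$. It remains to check the displayed equivalence for pairs of the form $y_l'$, $y_m$ and for $\zeta \in E \cap D$. If $\zeta \le \delta_{-1}$, then it holds because it holds in $r$ for $y_l$ and $y_m$. Otherwise $\zeta > \gamma_0$, and both sides are false.
\end{proof}

\section{Adding Monotone Maps} \label{reals}

In $V$, fix $\omega_1$ many strictly increasing functions from the reals to the reals with pairwise disjoint ranges. Let $X = \{ a_\xi : \xi < \omega_1 \}$ be a set of reals of size $\omega_1$, enumerated without repetition, which is closed under these functions and under $a \mapsto -a$. Then $X \cong X^*$. Also, $X$ contains $\omega_1$ many disjoint copies of itself, so it embeds into each of its co-countable subsets in any extension preserving $\omega_1$. We use two posets. The first makes $X$ share an uncountable suborder with other sets of reals, and the second embeds $X$ into its uncountable subsets.

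In both chain condition proofs, $r$ mentions finitely many countable ordinals, each of which has finitely many associated reals. Separate the distinct reals among these by disjoint rational intervals, and let $\delta_{k+1} = \xi_{k+1} = \omega_1$. Call a copy \emph{similar} if $r'$ is obtained from $r$ by an order preserving substitution $\eta \mapsto \eta'$ of ordinals such that:
\begin{itemize}
\item if $\eta < \delta_0$, then $\eta' = \eta < \xi_0$;
\item if $\eta \in [\delta_i,\delta_{i+1})$, then $\eta' \in [\xi_i,\xi_{i+1})$;
\item each real associated with $\eta'$ lies in the interval chosen for the corresponding real associated with $\eta$.
\end{itemize}
Similarity has a finite description in $N$, and we keep only similar copies. For a similar copy as in Lemma \ref{copy}, the new ordinals of $r'$ lie in $[\xi_0,\delta_0)$, so none of them shares a block of $E$ with an ordinal of $r$.

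\begin{prop} \label{near step}
In $W[E]$ there is a c.c.c.\ poset of size at most $\kappa$ such that for every injection $f \in W$ from $\omega_1$ into the reals, some condition forces that the map $a_\xi \mapsto f(\xi)$ is monotone on an uncountable set.
\end{prop}

\begin{proof}
Say that $\xi$ and $\eta$ are \emph{$f$-concordant} if $(a_\xi - a_\eta)(f(\xi) - f(\eta)) > 0$. Given injections $f_1,\dots,f_n$, tuples $y, y' \in \omega_1^n$ are \emph{concordant} if $y_j$ and $y_j'$ are $f_j$-concordant for all $j$. Call $f_1,\dots,f_n$ \emph{dependent} if there is an uncountable set of tuples with pairwise disjoint ranges, no two of which are concordant. In $W$, let $\Ical$ be a maximal family of injections, no finitely many distinct members of which are dependent. In $W[E]$, let $\p(f)$ consist of all finite sets of pairwise $f$-concordant ordinals which meet each block of $E$ at most once, ordered by reverse inclusion. We use the finite support product of the posets $\p(f)$ for $f \in \Ical$.

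To see that it is c.c.c., apply Lemma \ref{ccc} to $\prod_j \p(f_j)$, where $f_1,\dots,f_n \in \Ical$ are distinct. The reals associated with $\eta$ are $a_\eta$ and the $f_j(\eta)$. By Lemma \ref{generic club}, each coordinate of $r$ has at most one element in $[\delta_i,\delta_{i+1})$. Let $J_i$ be the set of coordinates which have one. The $i$th piece of a similar copy is $(\xi_i,y)$, where $y$ is the $J_i$-tuple of its ordinals in $[\xi_i,\xi_{i+1})$.

We claim that if $J_i \ne \emptyset$, then the set of pieces whose tuple is concordant with that of $b_i$ is a test for $i$. Let $b_i \in Z \in N_i$. We may assume that each member of $Z$ has the form $(\xi,y)$, where $y$ is a $J_i$-tuple of ordinals which are at least $\xi$. Associate with it the real vector $(a_{y_j},f_j(y_j) : j \in J_i)$. Remove from $Z$ every bounded subset which is obtained by restricting this vector to a rational open box. The remaining set $Z_0$ is in $N_i$ and contains $b_i$, since the set removed is bounded. The members of $Z_0$ which are concordant with no member of $Z_0$ also form a bounded set, for otherwise the functions $f_j$ for $j \in J_i$ would be dependent. This set is in $N_i$, so $b_i$ is concordant with some $c \in Z_0$. Concordance is an open condition, so a small rational box around the vector of $c$ defines the required set $U \in N$.

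By Lemma \ref{branching}, there is a similar copy in $P$, with $\xi_0 > \epsilon$, whose $i$th piece is concordant with $b_i$ for every $i$. So for each ordinal $\eta \ge \delta_0$ in the $j$th coordinate of $r$, $\eta$ and $\eta'$ are $f_j$-concordant. All other pairs are handled by the rational intervals. Hence $r$ and $r'$ are forced to be compatible, and the product is c.c.c.

If $f \in \Ical$, then by (F5) some condition forces that the generic set for $\p(f)$ is uncountable, and our map is increasing on it. If $f \notin \Ical$, then $f, f_1,\dots,f_n$ are dependent for some distinct $f_1,\dots,f_n \in \Ical$, where possibly $n = 0$. For each tuple $(y_0,\dots,y_n)$ in a witnessing set, consider the condition whose coordinate at $f_j$ is $\{ y_j \}$ for $1 \le j \le n$. By (F5), some condition forces that uncountably many of these are in the generic filter. No two of the corresponding ordinals $y_0$ are $f$-concordant, so our map is decreasing on an uncountable set.
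\end{proof}

\begin{prop} \label{minimal step}
In $W[E]$ there is a c.c.c.\ poset of size at most $\kappa$ which forces that $X$ embeds into every uncountable subset of $X$ lying in $W$.
\end{prop}

\begin{proof}
Call $Y \subseteq \omega_1$ in $W$ a \emph{label} if $\{ a_\eta : \eta \in Y \}$ is $\omega_1$-dense, that is, it is non-empty, has no endpoints, and has uncountably many members between any two of its members. Every uncountable subset of $\omega_1$ in $W$ includes a label. A condition is a finite set $r$ of triples $(Y,\xi,\eta)$, where $Y$ is a label and $\eta \in Y$. We call $\xi$ the \emph{source} and $\eta$ the \emph{target}, and require:
\begin{enumerate}
\item for each triple, $\xi < \eta$ and $E \cap (\xi,\eta]$ is finite and non-empty;
\item two triples whose targets lie in the same block of $E$ have the same source and the same target;
\item for each $Y$, $\{ (a_\xi,a_\eta) : (Y,\xi,\eta) \in r \}$ is a strictly increasing function.
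\end{enumerate}
The order is reverse inclusion.

Fix a label $Y$. By Lemma \ref{generic club}(1), all but countably many blocks of $E$ have the following property: for every rational interval containing uncountably many $a_\eta$ with $\eta \in Y$, one such $\eta$ lies in the block. So for all large $\xi$, any condition can be extended to have a triple with label $Y$ and source $\xi$, by choosing a target in an unused block among the first $\omega$ many after that of $\xi$. Thus the poset embeds a co-countable subset of $X$, and hence $X$ itself, into $\{ a_\eta : \eta \in Y \}$.

Given uncountably many conditions, we may assume that their sets of labels have a fixed size $n$ and form a $\Delta$-system. Replace the labels in each condition injectively by numbers less than $n$, in the same way on the root. If the union of two relabeled conditions satisfies (1)--(3), then so does the union of the originals. So it suffices to show that the poset of finite subsets of $n \times \omega_1 \times \omega_1$ satisfying (1)--(3) is c.c.c. We use Lemma \ref{ccc}, associating $a_\eta$ with $\eta$.

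As $q$ is $N$-generic, it forces that $\delta_0$ is a limit point of $E$. So by (1), no triple of $r$ has $\xi < \delta_0 \le \eta$. By Lemma \ref{generic club}, each interval $[\delta_i,\delta_{i+1})$ contains at most one target, and its unique source lies in $[\delta_0,\delta_i)$. The $i$th piece of a similar copy is $(\xi_i,y)$, where $y$ lists its ordinals in $[\xi_i,\xi_{i+1})$ with the target marked, if there is one.

Suppose that $b_i$ has a target $\eta$. We claim that the pieces whose target $\eta'$ satisfies $a_{\eta'} < a_\eta$ form a test for $i$. Let $b_i \in Z \in N_i$. We may assume that each member of $Z$ has a target which is at least its height. Let $u^*$ be the supremum, in the extended reals, of all rationals $u$ such that the members of $Z$ with $a_{\eta'} < u$ form a bounded set. Then the members of $Z$ with $a_{\eta'} \le u^*$ form a bounded set in $N_i$, so $u^* < a_\eta$. For any rational $u$ between $u^*$ and $a_\eta$, the inequality $a_{\eta'} < u$ defines the required set $U \in N$. Symmetrically, the pieces with $a_{\eta'} > a_\eta$ form a test.

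Now choose the pieces of a copy successively in $P$, using Lemma \ref{branching}. When we reach a target $\eta$ with source $\xi$, the ordinal $\xi'$ has already been chosen and is different from $\xi$. So we can choose the next piece so that $a_{\eta'} < a_\eta$ iff $a_{\xi'} < a_\xi$. Together with similarity, this gives (3) for $r \cup r'$. Requirements (1) and (2) are inherited from $r$ and $r'$.
\end{proof}

\section{The Model} \label{model}

Apply Theorem \ref{iteration} with $\Phi(\nu,\B)$ equal to the completion of $\B * \dot \q * \dot \p$. Here $\dot \q$ is the club poset for $\nu$ and $\B$, and $\dot \p$ is one of five c.c.c.\ posets, each of which is used for cofinally many $\nu$. Four of them are given by Propositions \ref{section step}, \ref{iso step}, \ref{near step}, and \ref{minimal step}. The fifth is the standard poset of size $\kappa$ which forces $\MA$ and $2^\omega = \kappa$; it exists because $\kappa^{\omega_1} = \kappa$ in $W[E]$. By Proposition \ref{successor}, $\Phi$ is as required. Let $G$ be generic on $\B_\lambda$, and let $G_\nu = G \cap \B_\nu$.

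\begin{prop} \label{properties}
In $V[G]$, $\lambda = \omega_2$, $2^\omega = \kappa$, and the following hold:
\begin{enumerate}
\item $\MA$, Measuring, and Chang's Conjecture;
\item any two normal Aronszajn trees are club isomorphic;
\item $X$ embeds into every uncountable set of reals;
\item for every $\omega_1$-tree, every maximal filter of systems contains a section.
\end{enumerate}
\end{prop}

\begin{proof}
The forcing is proper and $\lambda$-c.c., so $\lambda = \omega_2$ by Lemma \ref{generic club}(3). It adds $\kappa$ many reals and has size $\kappa = \kappa^{<\lambda}$, so $2^\omega = \kappa$. Every subset of $\omega_1$ lies in some $V[G_\nu]$ with $\nu < \lambda$. Being c.c.c.\ and being Aronszajn are downwards absolute to these models. So we obtain $\MA$ from the fifth poset, Measuring from Lemma \ref{generic club}(2), and (2) from Proposition \ref{iso step}. Chang's Conjecture is Theorem \ref{iteration}(d).

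We claim that every continuous minimal system in $V[G]$ includes a section. Suppose that $p$ forces that $\dot F$ is a counterexample. Choose a stage $\nu$ at which Proposition \ref{section step} is used, such that $p \in \B_\nu$ and the tree and $\dot F$ have $\B_\nu$-names. By Lemma \ref{nonminimal}, $p$ forces that $\dot F$ is continuous and minimal in the extension by $\B_\nu$. So some extension of $p$ in $\B_{\nu+1}$ forces that $\dot F$ includes a section or is not minimal. Both alternatives persist to the final model, which is a contradiction. A minimal system agrees with any section it includes on a club of levels, so (4) follows from Proposition \ref{principal}.

The same density argument, using Proposition \ref{near step}, shows that for every injection $f \in V[G]$ from $\omega_1$ into the reals, the map $a_\xi \mapsto f(\xi)$ is monotone on an uncountable set. Since $X \cong X^*$, every uncountable set of reals contains a copy of an uncountable subset of $X$. By Proposition \ref{minimal step}, it contains a copy of $X$.
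\end{proof}

\section{The Basis} \label{basis}

We work in $V[G]$. The next result gives the coloring axiom of Abraham and Shelah \cite{AS} for coherent binary trees, with an extra clause for later use.

\begin{prop} \label{coloring}
Let $T \subseteq {}^{<\omega_1}2$ be a coherent Aronszajn tree, $K \subseteq T$, and $D \subseteq \omega_1$ a club. Then there is an uncountable antichain $A \subseteq T \res D$ such that:
\begin{enumerate}
\item[(a)] the meets of distinct members of $A$ are either all in $K$ or all outside $K$;
\item[(b)] there are no distinct $s, t, u \in A$ such that $\Delta(s,t)$, $\Delta(s,u)$, and $\Delta(t,u)$ lie in one block of $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k_\xi \in \Omega(T)$ be the characteristic function of $K$ on $T_\xi$. For a downwards closed set $Z \subseteq T$ and $t \in Z$, let $\Delta(Z,t)$ be the set of all $\Delta(s,t)$ for $s \in Z$ incomparable with $t$. Let $F^Z$ consist of all points $c$ such that, for every $t \in Z$ whose height is the level of $c$, $c$ is in the closure of $\{ k_\xi : \xi \in \Delta(Z,t) \}$. This set is closed, because $\Delta(Z,t \res \zeta) \subseteq \Delta(Z,t)$.

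We claim that the intersection of any finitely many sets $F^Z$ has unbounded support. Let $N$ be a model containing $T$ and the sets $Z$ in question, and let $\delta = \delta_N$. By compactness, the intersection has a point of level $\delta$ provided that $\bigcap_{1 \le j \le n} \Delta(Z_j,t_j)$ is cofinal in $\delta$ whenever $Z_j \in N$ and $t_j \in Z_j \cap T_\delta$. Let $\gamma < \delta$ be any ordinal such that the $t_j$ agree on $[\gamma,\delta)$. Let $Y$ be the set of all $s \in T$ extending $t_1 \res \gamma$ such that for each $j$, replacing $s \res \gamma$ by $t_j \res \gamma$ gives a member of $Z_j$. Then $Y \in N$ and $t_1 \in Y$, so $Y$ is uncountable and hence is not a chain. Thus some $s \in Y \cap N$ is incomparable with $t_1$. The ordinal $\Delta(s,t_1)$ is at least $\gamma$ and belongs to each $\Delta(Z_j,t_j)$. This proves the claim.

By Proposition \ref{properties}(4), there is a section $x$ such that for every $Z$, $x_\delta \in F^Z$ for club many $\delta$. For each limit $\delta \in D \cap \supp(x)$ choose $v_\delta \in T_\delta$. By continuity, $x_\xi(v_\delta \res \xi) = x_\delta(v_\delta)$ for all large $\xi < \delta$ in $\supp(x)$. Pressing down and using that $T$ is special, we obtain an uncountable antichain $A_0 \subseteq T \res D$, a color $i < 2$, and $\gamma^* < \omega_1$ such that $x_\xi(u \res \xi) = i$ whenever $u \in A_0$, $\xi \in \supp(x)$, and $\gamma^* < \xi \le \dom(u)$.

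Let $\p$ be the poset of finite subsets of $A_0$ which satisfy (b) and all of whose meets have color $i$, that is, lie in $K$ iff $i = 1$. By $\MA$, it suffices to show that $\p$ is c.c.c. Let $\Acal \subseteq \p$ be uncountable. Take a model $N$ containing all of these objects, and let $\delta = \delta_N$ and $p \in \Acal \setminus N$. Let $u_1,\dots,u_n$ be the members of $p$ of height at least $\delta$. Fix $\gamma \in D \cap \delta$ above the heights of the other members of $p$, such that the $u_j$ agree on $[\gamma,\delta)$.

Consider all pairs $(\delta',p')$ such that $\delta' \in D \setminus \gamma$, $p' = (p \cap N) \cup \{ u_1',\dots,u_n' \}$ is in $\Acal$, each $u_j'$ has height at least $\delta'$ and extends $u_j \res \gamma$, and the $u_j'$ agree on $[\gamma,\delta')$. Let $Z$ be the downward closure of the set of all resulting elements $u_1' \res \delta'$. Then $Z \in N$ and $u_1 \res \delta \in Z$. We have $x_\delta \in F^Z$, and $x_\delta(u_j \res \delta) = i$ for all $j$. So there is $\xi > \gamma$ in $\Delta(Z,u_1 \res \delta)$ such that $k_\xi(u_j \res \xi) = i$ for all $j$. Choose $(\delta',p')$ as above with $\Delta(u_1' \res \delta',u_1) = \xi$. Then $p' \ne p$, and $\gamma < \xi < \min(\delta,\delta')$.

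For all $j$ and $l$, either $u_j' \wedge u_l = u_l \res \xi$, or else $u_j' \wedge u_l = u_j \wedge u_l$ has height less than $\gamma$. So all meets in $p \cup p'$ have color $i$. Suppose that a triple from $p \cup p'$ violates (b). Two of its members lie in the same one of $p$ and $p'$. Their meet has height less than $\gamma$ or at least $\min(\delta,\delta')$, so the block in question is not that of $\xi$. The triple also contains some $u_j'$ and some $u_l$. It follows that all three meets have height less than $\gamma$. Replacing each $u_j'$ by $u_j$ now gives a violation of (b) in $p$, which is impossible. So $p \cup p' \in \p$.
\end{proof}

The last step is a version of the reduction in \cite{AS, lipschitz}, which we include for completeness.

\begin{prop} \label{compatible}
Any two Aronszajn lines $L_0$ and $L_1$ have uncountable suborders which are isomorphic or anti-isomorphic.
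\end{prop}

\begin{proof}
Let $S_0$ and $S_1$ be trees given by (F1) for $L_0$ and $L_1$, and let $T$ be given by (F2). Fix a club $D$ and isomorphisms $\varphi_j : T \res D \to S_j \res D$ for $j < 2$. By Proposition \ref{coloring}, there is an uncountable antichain of $T$ satisfying (b). Its downward closure $U$ is a coherent Aronszajn tree.

Consider $w \in U$, and let $\zeta$ be the least member of $D$ above the height of $w$. By (b), $w$ has at most two extensions in $U_\zeta$. Put $w$ in $K$ if it has two, and their images under $\varphi_0$ and under $\varphi_1$ are lexicographically ordered in the same way. Let $A \subseteq U \res D$ be given by Proposition \ref{coloring} for $U$ and $K$. If $s, t \in A$ are distinct and $w = s \wedge t$, then $s \res \zeta$ and $t \res \zeta$ are the two extensions of $w$ in $U_\zeta$, and the order of $\varphi_j(s)$ and $\varphi_j(t)$ is that of $\varphi_j(s \res \zeta)$ and $\varphi_j(t \res \zeta)$. So by (a), the map $\varphi_0(s) \mapsto \varphi_1(s)$ between the antichains $\varphi_0[A]$ and $\varphi_1[A]$ is either order preserving or order reversing. These antichains embed into $L_0$ and $L_1$.
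\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The forcing is $\B_\lambda$, and (1) holds by Proposition \ref{properties}. Let $C$ be a Countryman line and let $L$ be an uncountable linear order which contains neither $\omega_1$ nor $\omega_1^*$. If $L$ contains a copy of an uncountable set of reals, then it contains a copy of $X$ by Proposition \ref{properties}(3). Otherwise $L$ is Aronszajn. By Proposition \ref{compatible}, it contains a copy of an uncountable suborder of $C$ or of $C^*$. By (F4), it contains a copy of $C$ or of $C^*$.
\end{proof}

\section{Further Results and Open Problems} \label{problems}

A diagonal argument in the style of Sierpi\'nski shows that the restriction on the cofinality of the continuum in Theorem \ref{main} cannot be removed.

\begin{prop} \label{optimal}
If the uncountable linear orders have a finite basis, then $\mathrm{cf}(2^\omega) \ge \omega_2$.
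\end{prop}

\begin{proof}
There are only $2^\omega$ many increasing maps from a given set of reals into the reals. So a finite basis yields a family $\Fcal$ of at most $2^\omega$ many sets of reals of size $\omega_1$ such that every uncountable set of reals includes a member of $\Fcal$. If \textsf{CH} holds, enumerate $\Fcal$ as $\langle Y_\xi : \xi < \omega_1 \rangle$ and choose $x_\xi, y_\xi \in Y_\xi$, all distinct. If $2^\omega > \omega_1$ has cofinality $\omega_1$, write $\Fcal$ as an increasing union of families $\Fcal_\xi$, for $\xi < \omega_1$, of size less than $2^\omega$, and choose distinct reals $x_\xi \notin \bigcup \Fcal_\xi$. In both cases $\{ x_\xi : \xi < \omega_1 \}$ includes no member of $\Fcal$.
\end{proof}

The measurability of $\lambda$, as opposed to its inaccessibility, is used only to obtain Chang's Conjecture, which in turn is used only in Proposition \ref{principal}.

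\begin{problem}
Is the consistency of a five element basis with $2^\omega > \omega_2$ provable from the consistency of \textsf{ZFC} alone?
\end{problem}

Under the Proper Forcing Axiom, any set of reals of size $\omega_1$ can serve as the separable member of the basis. Our proof gives this only for those sets which embed into $X$.

\begin{problem}
Is Shelah's conjecture consistent with $2^\omega > \omega_2$ together with the statement that all $\omega_1$-dense sets of reals of size $\omega_1$ are isomorphic?
\end{problem}

Finally, the club filter on $\omega_1$ is generated by $\omega_2$ many sets in our model, and we obtain Martin's axiom only for $\omega_1$ many dense sets.

\begin{problem}
Is Shelah's conjecture consistent with $\textsf{MA}_{\omega_2}$?
\end{problem}

\end{document}
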